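# The cohomology of admissible p-adic period domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the compactly supported ℓ-adic cohomology of the admissible period domain of every local Shimura datum. For basic data we also treat torsion coefficients and all Newton strata. The proof places the generalized Steinberg representations in a lattice of sheaves on Bun_G, on which Hecke operators act by translation.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite and let $(G,b,\mu)$ be a local Shimura datum: $G$ is connected reductive over $F$, $\mu$ is minuscule, and $b\in B(G,\mu)$. The flag variety $\mathcal F$ of $\mu$ has two $G_b(F)$-stable open subspaces $\mathcal F^a\subset\mathcal F^{wa}$. The admissible locus $\mathcal F^a$ is the image of the period map of the local Shimura variety. The weakly admissible locus $\mathcal F^{wa}$ is an approximation to it defined by linear algebra.

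**Known results.** Schneider and Stuhler [SS] computed the cohomology of Drinfeld's space. Orlik [O2, O3] computed $H^*_c(\mathcal F^{wa})$ for $G$ quasi-split, $b$ basic and $\ell$ sufficiently generic. That problem motivated his computation of the Ext groups between generalized Steinberg representations [O1], obtained independently by Dat [Da]. Colmez, Dospinescu, Hauseux and Nizioł [CDHN] extended Orlik's formula to $p$-adic coefficients.

For basic $b$, Chen, Fargues and Shen [CFS] proved that $\mathcal F^a=\mathcal F^{wa}$ only in the fully Hodge–Newton decomposable cases, which form a short list [GHN]. The general problem is recorded in [CDHN, §1.2]: "In general, we do not know how to describe the ℓ-adic étale cohomology (with compact support) of $\mathcal F^a$, even for $\ell\ne p$." We solve it for $\ell\neq p$, with no assumption on $G$ or $b$.

**Notation.** Let $H$ be the quasi-split inner form of $G_{\rm ad}$, with Borel pair $T\subset B$, absolute Weyl group $W$ and half-sum of positive roots $\rho$. Let $\Gamma$ be the Galois group of $F$ and $\Delta$ the set of $\Gamma$-orbits of simple roots. For $a\in\Delta$, let $\omega_a$ be the sum of the fundamental weights indexed by $a$, and write
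$$\lambda_a=\langle\lambda,\omega_a\rangle\qquad(\lambda\in X_*(T)_{\mathbb R}).$$
View $\mu$ and the Newton point $\nu_b$ as dominant elements of $X_*(T)_{\mathbb Q}$. Write $G_{\rm ad}=H_{b_0}$ with $b_0$ basic, and let $\varepsilon_a\in[0,1)$ be the fractional part of the pairing of $\omega_a$ with the Kottwitz invariant of $b_0$. If $G$ is quasi-split, then $\varepsilon_a=0$.

For a set $S$ of relative simple roots of a $p$-adic reductive group $J$, let $Q_S$ be the standard parabolic whose unipotent radical contains exactly the simple roots in $S$. Put
$$i^S=C^\infty(Q_S\backslash J),\qquad v^S=i^S\Big/\sum_{U\subsetneq S}i^U .$$
Thus $v^\emptyset=\mathbf 1$. Define
$$e(x)=\begin{cases}0&x\le0,\\ 2x-1&x\in\mathbb Z_{>0},\\ 2\lfloor x\rfloor& x>0,\ x\notin\mathbb Z.\end{cases}$$

The coefficient field $\Lambda$ is either $\overline{\mathbb Q}_\ell$ with any $\ell\ne p$, or $\overline{\mathbb F}_\ell$ with $\ell$ large (§2.1). Cohomology is taken over $\mathbb C_p$. Fix a finite Galois extension $F'/F$ splitting $G$, with residue field of order $q$, and a geometric Frobenius element $\gamma$ of $F'$.

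**Theorem A.** *Let $b$ be basic. The relative simple roots of $G_b$ are indexed by the $a\in\Delta$ with $\mu_a+\varepsilon_a\in\mathbb Z$. For $\lambda\in W\mu$ put $x_a=\lambda_a+\varepsilon_a$ and*
$$S(\lambda)=\{a: x_a\in\mathbb Z_{>0}\},\qquad n(\lambda)=\langle2\rho,\mu-\lambda\rangle+\sum_{a\in\Delta}e(x_a).$$
*Then, in the derived category of smooth $G_b(F)$-representations,*
$$R\Gamma_c(\mathcal F^a,\Lambda)\cong\bigoplus_{\lambda\in W\mu}v^{S(\lambda)}[-n(\lambda)].$$
*On the summand indexed by $\lambda$, the only eigenvalue of $\gamma$ is $q^{\langle\rho,\mu-\lambda\rangle}$. For large $\ell$, the same formula gives the representations $H^i_c(\mathcal F^a,\mathbb Z/\ell^r)$.*

Orlik's formula for $\mathcal F^{wa}$ has $|S(\lambda)|$ in place of $\sum e(x_a)$. So the same representations occur, but each moves up by twice the number of pairs $(a,k)$ with $k\in\mathbb Z$ and $0<k<x_a$. Nothing moves exactly when $\mu_a+\varepsilon_a\le1$ for all $a$. This is the criterion of [GHN] for full Hodge–Newton decomposability.

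For example, take $G=GL_5$ and $\mu=(1,1,0,0,0)$. Then $\mathcal F^{wa}$ is the whole Grassmannian, with Betti numbers $1,1,2,2,2,1,1$ in degrees $0,2,\dots,12$. The compactly supported Betti numbers of $\mathcal F^a$ are $0,2,2,2,2,1,1$.

**Theorem B.** *Let $b$ be arbitrary. For $\lambda\in W\mu$ and $u\in W^\Gamma\nu_b$ put $x_a=\lambda_a-u_a+\varepsilon_a$. Call $(\lambda,u)$ relevant if, for all $a\in\Delta$ and $\alpha\in a$,*
$$\langle\alpha,u\rangle>0\Rightarrow x_a\in\mathbb Z_{>0},\qquad \langle\alpha,u\rangle<0\Rightarrow x_a\in\mathbb Z_{\le0}.$$
*Put $S(\lambda,u)=\{a:\langle\alpha,u\rangle=0,\ x_a\in\mathbb Z_{>0}\}$. Then*
$$R\Gamma_c(\mathcal F^a,\Lambda)\cong\bigoplus_{(\lambda,u)\ \rm relevant}\sigma(-u,S(\lambda,u))\Big[-\langle2\rho,\mu-\lambda+\nu_b+u\rangle-\sum_ae(x_a)\Big].$$
*Here $\sigma(\nu,S)$, defined in (6.1), is parabolically induced from a twisted generalized Steinberg representation. The eigenvalues of $\gamma$ are as in Theorem A.*

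*More generally, let $S_0$ be a set of relative simple roots of $G$. Replace $\varepsilon_a$ by $1$ for $a\in S_0$ and shift by $[|S_0|]$. The formula then computes $R\Gamma_c$ with coefficients in the sheaf attached to $v^{S_0}$ by the universal $G(F)$-torsor on $\mathcal F^a$.*

The last statement describes the generalized Steinberg parts of the cohomology of every local Shimura variety. Newton strata are treated in Theorem 10. We do not determine the monodromy operator.

The proofs rest on the following result. Let $j$ be the inclusion of the semistable locus in $\mathrm{Bun}_H$.

**Theorem C.** *There are complexes $K_\lambda$ on $\mathrm{Bun}_H$, indexed by $\lambda\in X_*(T)$, with the following properties.*

1. *If $-1\le\lambda_a\le0$ for all $a$, then $K_\lambda=j_!v^S[-|S|]$ on the component of degree $\lambda$, where $S=\{a:\lambda_a=-1\}$.*
2. *For every representation $V$ of $\hat H$, the Hecke operator satisfies $T_VK_\eta\cong\bigoplus_\lambda V_\lambda\otimes K_{\eta+\lambda}[-\langle2\rho,\lambda\rangle]$.*
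3. *If $\lambda$ and $\eta$ have the same class in $\pi_1(H)_\Gamma$, then $R\mathrm{Hom}(K_\lambda,K_\eta)\cong\Lambda[-2\sum_a\max(\lambda_a-\eta_a,0)]$.*

Restricted to the unit cube in (1), statement (3) is the theorem of Orlik and Dat.

**Sources of ideas.** Splitting Hecke operators under the centralizer of a parameter goes back to Fargues–Scholze [FS, X.2]. It is used under genericity assumptions in [HJ, Ng, Zo], whereas we work at the non-generic parameter of the trivial representation. The $K_\lambda$ are modelled on Arthur's truncation of the constant function [Ar]. I was also guided by the expectation that generalized Steinberg representations correspond to line bundles on a component of the stack of L-parameters [He, Zh]. The induction in §6 is modelled on the window arguments of [ŠV]. No conjecture is assumed.

## 2. Conventions and quoted results

In §§2–5, $H$ is any quasi-split connected reductive group split by $F'$, so the results also apply to Levi subgroups. Fundamental weights are taken in the span of the roots. Let $P_S\supset M_S$ be the standard parabolic and Levi subgroup attached to $S\subset\Delta$ as above. In particular $P_a$ is maximal.

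Choose a simple coroot $\alpha_a$ in each orbit, and put $\alpha_U=\sum_{a\in U}\alpha_a$. Adding $\alpha_a$ to $\lambda$ raises $\lambda_a$ by $1$ and fixes the other coordinates. If $\lambda$ and $\eta$ have the same class in $\pi_1(H)_\Gamma$, then all $\lambda_a-\eta_a$ are integers.

### 2.1. Coefficients

Fix a finite set $\Xi$ of dominant cocharacters that generates $X_*(T)$ and contains $2\rho^\vee$. We call $\ell$ *large* if:

- the order of $q$ modulo $\ell$ exceeds $\langle2\rho,\lambda\rangle$ for all $\lambda\in\Xi$;
- $\ell$ satisfies the hypotheses of [O1], [Da] and [FS, Theorem X.0.1] for $PGL_2$ and for all inner forms of Levi subgroups of $H$.

This excludes finitely many primes.

We use the six-functor formalism specified in [HHS, §1], which is based on [Sc]. For $\overline{\mathbb F}_\ell$ it is the étale formalism of [FS]. We fix a square root of the residue cardinality of $F$ in $\Lambda$. Parabolic induction and Jacquet modules are unnormalized unless stated otherwise.

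### 2.2. Representations

**(R1)** The complex $0\to i^\emptyset\to\bigoplus_{a\in S}i^{a}\to\dots\to i^S\to v^S\to0$ is exact [O1, Proposition 11].

**(R2)** The $v^S$ are irreducible and pairwise non-isomorphic (see [O1, §2]). If $J$ is semisimple, then $R\mathrm{Hom}_J(v^S,v^U)=\Lambda[-|S\triangle U|]$. For any reductive $J$, $\mathrm{Ext}^1(v^S,v^U)\ne0$ when $|S\triangle U|=1$ [O1, Theorem 1 and Corollary 2].

Let $R$ be any parabolic $F$-subgroup with standard Levi factor $L=M_S$. Let $\rho_R$ be the half-sum of the roots in its unipotent radical, and let $\theta_R$ be the sum of the *negative* roots in that radical. Then $\theta_R$ is a character of $L$. If $\rho_L$ is the half-sum of the positive roots of $L$, we have
$$\rho_L+\rho_R-\theta_R=\rho. \tag{2.1}$$
Put $\pi_R=\mathrm{Ind}_R^H|\theta_R|$. It is the normalized induction of a character that does not depend on $R$. By [BDK, Lemma 5.4], and the Brauer–Nesbitt principle modulo $\ell$, we get:

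**(R3)** $\pi_R$ has the same Jordan–Hölder factors as $\pi_{P_S}=i^S$. These are the $v^U$ with $U\subset S$, each occurring once.

Note that $|\theta_{P_a^-}|$ is the modulus character $\delta_{P_a^-}$. Let $\zeta_a$ be the sum of the coroots of the unipotent radical of $P_a$. It is a central cocharacter of $M_a$. Let $z=\zeta_a(t)$, where $t\in F^\times$ has $|t|=q^{\pm1}$.

**Lemma 1.** *(i) Let $J$ be an inner form of $H$ and let $a\in S$. Then $1$ is not an eigenvalue of $z$ on the Jacquet module of $v^S$ along $Q_a$.*

*(ii) Let $J=H(F)$ and $a\notin S$. Then $\delta_{P_a^-}(z)$ is not an eigenvalue of $z$ on the Jacquet module of $v^S$ along $P_a^-$.*

*Proof.* Let $Q=MN$ be the parabolic in question. The Jacquet module $(i^S)_N$ is filtered by the $Q$-orbits of conjugates $Q'$ of $Q_S$, and we may take each $Q'$ to contain the maximal split torus. On the piece of $Q'$, the element $z$ acts by $|\det(z\mid \mathrm{Lie}\,N/\mathrm{Lie}(N\cap Q'))|$ [O1, proof of Proposition 15]. By §2.1, this equals $1$ only if $N\subset Q'$, and it equals $\delta_Q(z)$ only if $N\cap Q'=1$.

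In (i), the condition $N\subset Q'$ singles out the closed orbit, whose piece is $C^\infty((Q_S\cap M)\backslash M)$. The inclusion $i^{S\setminus a}\subset i^S$ is an isomorphism on this piece. Hence the piece disappears in $v^S$.

In (ii), the condition $N\cap Q'=1$ forces $Q'\subset P_a$. This is impossible for $a\notin S$. ∎

### 2.3. Bundles and Eisenstein functors

Write $D(H)=D(\mathrm{Bun}_H,\Lambda)$. We index the components of $\mathrm{Bun}_H$ by the degree $\kappa\in\pi_1(H)_\Gamma$, which is minus the Kottwitz invariant. Let $\Lambda_\kappa$ be the constant sheaf on that component.

Sheaves on a stratum $i_b:\mathrm{Bun}_H^b\to\mathrm{Bun}_H$ are identified, by pullback, with complexes of smooth $H_b(F)$-representations [FS, V.2.2]. The component of degree $\lambda$ has one semistable stratum, $[*/H_b(F)]$. By Kottwitz's classification of basic classes, $H_b$ has a parabolic of type $P_S$ exactly when $\lambda_a\in\mathbb Z$ for all $a\in S$.

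For $\mathrm{Bun}_L\xleftarrow{\mathfrak q}\mathrm{Bun}_R\xrightarrow{\mathfrak p}\mathrm{Bun}_H$ put $\mathrm{Eis}_R=\mathfrak p_!\mathfrak q^*$. These functors are transitive, by base change. We use four standard facts.

**(E1)** Let $A$ be supported on the component $\eta$ of $\mathrm{Bun}_{M_a}$. Then $j^*\mathrm{Eis}_{P_a}A=0$ if $\eta_a>0$, and $j^*\mathrm{Eis}_{P_a^-}A=0$ if $\eta_a<0$. This follows from the definition of semistability.

**(E2)** On a component of $\mathrm{Bun}_L$ whose slope is central in $H$, we have $j^*\mathrm{Eis}_R=\mathrm{Ind}\circ j^*$ and $\mathrm{Eis}_R\,j_!=j_!\circ\mathrm{Ind}$.

Indeed, the adjoint bundle of the induced $H$-bundle is filtered by bundles of degree $0$, one of which is the adjoint bundle of the $L$-bundle. So the $H$-bundle is semistable exactly when the $L$-bundle is. Over this locus $\mathfrak p$ is $[*/Q]\to[*/H_b(F)]$ for a parabolic $Q$, since $H^1$ vanishes in slope $0$.

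**(E3)** Let $P$ be the Harder–Narasimhan parabolic of $b$. View a representation $\sigma$ of $H_b(F)$ as a sheaf on the corresponding semistable stratum for the Levi factor. Then $\mathrm{Eis}_P(j_!\sigma)=i_{b!}\sigma$.

**(E4)** In the same situation, $R\mathrm{Hom}(\mathrm{Eis}_{P^-}j_!(\sigma\otimes\delta_{P^-}),Y)\cong R\mathrm{Hom}(\sigma,i_b^*Y)$, up to a shift depending only on $b$.

For (E3) and (E4), see [HHS, Corollary 2.2.5], where the functors are normalized. The character in (E4) comes from the dualizing complex computed in [HI].

For a character $\theta$ of $L$, we also write $|\theta|$ for the local system on $\mathrm{Bun}_L$ pulled back from the character $|\cdot|$ on each component $[*/F^\times]$ of $\mathrm{Bun}_{\mathbb G_m}$. Put
$$E_R(A)=\mathrm{Eis}_R(A\otimes|\theta_R|).$$
By (E2), $E_R(j_!\mathbf 1)=j_!\pi_R$ in degree $0$.

### 2.4. Hecke operators

We have $T_V(A)=h_{2!}(h_1^*A\otimes\mathcal S_V)$, with an action of the Weil group of $F'$ [FS, IX.2]. After composing with the Chevalley involution if necessary, the following normalization holds. The fibre of $h_2$ over $\mathcal E$ is the affine Grassmannian, carrying the Satake sheaf $\mathcal S_V$, and its point indexed by $\lambda$ is a modification of degree $\deg\mathcal E-\lambda$. The functors $T_V$ preserve the property of being supported on finitely many strata.

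We use the following results of [FS].

**(H1)** Perfect complexes on the stack of L-parameters act on $D(H)$ (Theorem X.0.1). Evaluating parameters at $\gamma$, we get an action of the monoidal category of conjugation-equivariant vector bundles on $\hat H$. The bundle $V\otimes\mathcal O$ acts as $T_V$, and its tautological automorphism acts as $\gamma$. In particular, $C=\mathcal O(\hat H)^{\hat H}$ acts naturally on all objects, compatibly with the $T_V$.

**(H2)** We have $H^n(\mathrm{Gr},\mathcal S_V)=\bigoplus_{\langle2\rho,\lambda\rangle=n}V_\lambda(-n/2)$. Decompose $V|_{\hat L}=\bigoplus_{c\in\pi_1(L)}V_c$ by central characters. On the component $c$, the constant term of $\mathcal S_V$ along $R$ is $\mathcal S^L_{V_c}[-\langle2\rho_R,c\rangle](-\langle\rho_R,c\rangle)$ (VI.7 and IX.7).

**(H3)** On an irreducible representation, $C$ acts by evaluation at the image of $\gamma$ under its semisimple parameter. These parameters are compatible with class field theory, twisting and normalized parabolic induction (Theorem I.9.6).

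**(H4)** The map $\mathrm{Div}^1\to[*/F^\times]$, $x\mapsto\mathcal O(x)$, induces the reciprocity map, up to sign (II.2 and IX.6). This has two consequences.

- For a central $F$-rational cocharacter $\zeta$, the operator $T_\zeta$ is a twist by $\mathcal O(x)$. So $\gamma$ acts on $T_\zeta A$ through the central element $\zeta(t)$, where $|t|=q^{\pm1}$.
- We have $T^L_{V_c}(A\otimes|\theta|)\cong T^L_{V_c}(A)\otimes|\theta|$, with $\gamma$ multiplied by $q^{\iota\langle\theta,c\rangle}$. Here $\iota$ is a universal sign, which we determine in §3.

## 3. A lattice of autoequivalences

Let $s=(2\rho)(q^{1/2})\in\hat T$, so that $\lambda(s)=q^{\langle\rho,\lambda\rangle}$. Comparing heights of roots shows that $s$ is regular and has trivial stabilizer in $W$. Let $\mathfrak m\subset C$ be the maximal ideal of $s$.

Let $D_s(H)\subset D(H)$ consist of the objects killed by a power of $\mathfrak m$. This triangulated subcategory is stable under direct summands and Hecke operators. For a Levi subgroup $L$, define $D_s(L)$ in the same way using $\rho_L$.

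**Lemma 2.** *All $\Lambda_\kappa$, all $i_{b!}\Lambda$, and all $j_!v^S$ on all components lie in $D_s(H)$.*

*Proof.* An object with endomorphism ring $\Lambda$ is killed by a maximal ideal of $C$. If two objects killed by maximal ideals admit a nonzero map of any degree between them, the two ideals coincide.

By (H3), $\mathfrak m$ kills $j_!\mathbf 1$ in degree $0$, and hence kills $\Lambda_0$. The complex $T_V\Lambda_0$ is pulled back from the classifying stack of the connected positive loop group. So its cohomology sheaves are constant. Take $V$ irreducible with highest weight of class $\kappa$. By (H2), the top cohomology sheaf is $\Lambda_\kappa$, so $\mathfrak m$ kills $\Lambda_\kappa$.

For $U$ open, an endomorphism of the extension by zero $\Lambda_U$ is determined by its composite with $\Lambda_U\to\Lambda_\kappa$. So $\mathfrak m$ kills $\Lambda_U$. Each $i_{b!}\Lambda$ is a cone of a map between two such objects. Finally, the nonzero $\mathrm{Ext}^1$ groups in (R2) connect every $v^S$ to $\mathbf 1$. ∎

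**Proposition 3.** *There are exact autoequivalences $T_\lambda$ of $D_s(H)$, for $\lambda\in X_*(T)$, with*
$$T_\lambda T_\eta\cong T_{\lambda+\eta},\qquad T_V\cong\bigoplus_\lambda V_\lambda\otimes T_\lambda .$$
*The operator $\gamma$ preserves this decomposition, and $\gamma-q^{\langle\rho,\lambda\rangle}$ is nilpotent on each $T_\lambda A$. The shifted functors*
$$\tau_\lambda=T_\lambda[\langle2\rho,\lambda\rangle]$$
*satisfy $\tau_\lambda\Lambda_\kappa\cong\Lambda_{\kappa+\lambda}$.*

*Proof.* Let $\widehat C$ be the completion of $C=\mathcal O(\hat T)^W$ at $\mathfrak m$. Since $s$ is regular with trivial stabilizer, $\widehat C$ is the completed local ring of $\hat T$ at $s$. For the same reason, conjugation gives an equivariant isomorphism
$$\hat H/\hat T\times\mathrm{Spec}\,\widehat C\ \cong\ \hat H\times_{\mathrm{Spec}\,C}\mathrm{Spec}\,\widehat C .$$

Let $\mathcal A$ be the category of equivariant bundles $V\otimes\mathcal O$ on $\hat H$. Each object of $D_s(H)$ is killed by a power of $\mathfrak m$, so the action of $\mathcal A$ on $D_s(H)$ extends to $\mathcal A\otimes_C\widehat C$. Idempotents split in $D_s(H)$, so the action extends further to the idempotent completion.

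By flat base change and the isomorphism above, this completion is the monoidal category of $X_*(T)$-graded finite free $\widehat C$-modules. Let $T_\lambda$ be the action of the rank one module in degree $\lambda$. It is exact because it is a summand of some $T_V$. The tautological automorphism acts on this module by the function $\lambda\in\widehat C$, which is congruent to $\lambda(s)$ modulo $\mathfrak m$.

It suffices to prove the last assertion for $\lambda\in\pm\Xi$. Let $V$ be irreducible with extreme weight $\lambda$. By §2.1, no other weight of $V$ takes the value $\lambda(s)$ at $s$. Hence
$$T_\lambda A\text{ is the generalized }q^{\langle\rho,\lambda\rangle}\text{-eigenspace of }\gamma\text{ on }T_VA. \tag{3.1}$$
Take $A=\Lambda_\kappa$. By (H2), this summand has a single cohomology sheaf, which is constant of rank one and lies in degree $\langle2\rho,\lambda\rangle$. ∎

**Proposition 4.** *Let $R$ have standard Levi factor $L$. Suppose that $A\in D_s(L)$ and $E_R(A)\in D_s(H)$. Then, for all $\lambda$,*
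$$\tau_\lambda E_R(A)\cong E_R(\tau^L_\lambda A)[-2\langle\theta_R,\lambda\rangle].$$

*Proof.* We begin as in the proof of [FS, Theorem IX.7.2]. For $A'\in D(L)$, base change computes $T_V\mathrm{Eis}_R(A')$ on $\mathrm{Bun}_R\times_{\mathrm{Bun}_H,h_1}\mathrm{Hck}_H$. This stack is stratified by semi-infinite orbits. The strata are the stacks $\mathrm{Hck}_R^c$ of modifications of $R$-bundles of type $c\in\pi_1(L)$, and finitely many of them meet the support of $\mathcal S_V$.

On such a stratum, $h_2$ factors as
$$\mathrm{Hck}_R^c\to\mathrm{Hck}^c_L\times_{h_2,\mathrm{Bun}_L}\mathrm{Bun}_R\to\mathrm{Bun}_R\to\mathrm{Bun}_H .$$
The first arrow is a twisted form of $\mathrm{Gr}_R\to\mathrm{Gr}_L$, so it pushes $\mathcal S_V$ to its constant term. By excision, the projection formula and (H2), $T_V\mathrm{Eis}_R(A')$ has a finite $\gamma$-equivariant filtration with graded pieces
$$\mathrm{Eis}_R(T^L_{V_c}A')[-\langle2\rho_R,c\rangle](-\langle\rho_R,c\rangle).$$

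Take $A'=A\otimes|\theta_R|$, and apply (H4) and Proposition 3 for $L$. The graded pieces become direct sums of the objects
$$V_\eta\otimes E_R(T^L_\eta A)[-\langle2\rho_R,\eta\rangle],$$
and $\gamma$ has the single eigenvalue $q^{\langle\rho_L+\rho_R+\iota\theta_R,\eta\rangle}$ on the object indexed by $\eta$.

To find $\iota$, take $H=PGL_2$, $R=B^-$, $A=j_!\mathbf 1$ and $V$ the standard representation. Here $E_R(A)=j_!\pi_R$ lies in $D_s(H)$, by (R3) and Lemma 2. If $\iota=1$, the eigenvalues just computed are $q^{\pm3/2}$. But Proposition 3 says that $T_VE_R(A)$ is nonzero with eigenvalues $q^{\pm1/2}$. So $\iota=-1$.

By (2.1), the eigenvalue indexed by $\eta$ is therefore $q^{\langle\rho,\eta\rangle}$ in general. Passing to generalized eigenspaces is exact. For $\lambda\in\pm\Xi$, (3.1) now gives
$$T_\lambda E_R(A)\cong E_R(T_\lambda^LA)[-\langle2\rho_R,\lambda\rangle],$$
which is the assertion, by (2.1). It also shows that $\tau^L_\lambda A$ again satisfies the hypotheses. Iterating gives the result for all $\lambda$. ∎

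## 4. Truncations of the constant sheaf

For $\lambda\in X_*(T)$, let $\mathcal U_\lambda$ be the class of objects of $D_s(H)$ isomorphic to some $E_{P_a}(A)$, where $a\in\Delta$ and $A\in D_s(M_a)$ is supported on one component $\eta$ with $\eta_a>\lambda_a$.

Let $\mathcal C_\lambda$ consist of the objects $X\in D_s(H)$ that are supported on finitely many strata and satisfy $R\mathrm{Hom}(X,Y)=0$ for all $Y\in\mathcal U_\lambda$.

Let $\kappa$ be the class of $\lambda$. A *$\lambda$-truncation* is a map $K\to\Lambda_\kappa$ such that $K\in\mathcal C_\lambda$ and the cone is right orthogonal to $\mathcal C_\lambda$. Such a $K$ represents the functor $\mathrm{Hom}(-,\Lambda_\kappa)$ on $\mathcal C_\lambda$, so it is unique up to isomorphism. We denote it by $K_\lambda$.

**Proposition 5.** *Suppose that $-1\le\lambda_a\le0$ for all $a$, and put $S=\{a:\lambda_a=-1\}$. Then $K_\lambda$ exists and equals $j_!v^S[-|S|]$.*

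*Proof.* We first show that $j_!v^S\in\mathcal C_\lambda$. Let $E_{P_a}(A)\in\mathcal U_\lambda$, with $A$ supported on $\eta$. We may assume that $\eta$ has class $\kappa$. If $\eta_a>0$, the required vanishing follows from (E1).

Otherwise $-1\le\lambda_a<\eta_a\le0$ and $\eta_a-\lambda_a\in\mathbb Z$. So $\eta_a=0$ and $a\in S$. Write $Q_a=MN$. By (E2) and Frobenius reciprocity,
$$R\mathrm{Hom}(j_!v^S,E_{P_a}A)=R\mathrm{Hom}_M((v^S)_N,\,j^*A).$$
Since $\langle\rho_{M_a},\zeta_a\rangle=0$, Proposition 3 and (H4) show that $z-1$ is nilpotent on $j^*A$. By Lemma 1(i), it is invertible on $(v^S)_N$. As $z$ is central in $M$, the complex vanishes.

By (R1), there is a map $v^S[-|S|]\to\mathbf 1$ whose cone is a finite extension of shifts of the $i^U$ with $\emptyset\ne U\subset S$. Consider the composite
$$j_!v^S[-|S|]\to j_!\mathbf 1\to\Lambda_\kappa .$$
We show that the cones of both arrows are right orthogonal to $\mathcal C_\lambda$.

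For $a\in U\subset S$, (E2) gives $j_!i^U=E_{P_a}(j_!i^{U\setminus a})$, on a component with $\eta_a=0>\lambda_a$. By Lemma 2 for $H$ and $M_a$, this object lies in $\mathcal U_\lambda$. This handles the first cone.

The second cone is the constant sheaf on the unstable locus. Any object of $\mathcal C_\lambda$ is extended by zero from an open set with finitely many strata. So it suffices to show that $i_{b!}\Lambda\in\mathcal U_\lambda$ for non-basic $b$. Choose $P_a$ containing the Harder–Narasimhan parabolic of $b$. By (E3) and transitivity, $i_{b!}\Lambda=E_{P_a}(A)$, where $A$ is the constant sheaf on one stratum of $\mathrm{Bun}_{M_a}$. Its component satisfies $\eta_a>0\geq\lambda_a$. Lemma 2 finishes the proof. ∎

**Corollary 6.** *$K_\lambda$ exists for every $\lambda$, and $\tau_\eta K_\lambda\cong K_{\lambda+\eta}$.*

*Proof.* By Proposition 4, the equivalence $\tau_\eta$ maps $\mathcal U_\lambda$ onto $\mathcal U_{\lambda+\eta}$. It is a shifted summand of a Hecke operator, so it preserves finiteness of support. Hence it maps $\mathcal C_\lambda$ onto $\mathcal C_{\lambda+\eta}$. It maps $\Lambda_\kappa$ to $\Lambda_{\kappa+\eta}$ by Proposition 3. So it carries truncations to truncations, and $K_0$ exists by Proposition 5. ∎

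Together with Proposition 3, this proves parts (1) and (2) of Theorem C.

## 5. Stalks at basic points

The representation $\pi_{P_a^-}$ is the smooth dual of $C^\infty(P_a^-\backslash H(F))$, so it has the trivial representation as a quotient. By (R3), we get exact sequences
$$0\to\mathbf 1\to i^a\to v^a\to0,\qquad 0\to v^a\to\pi_{P_a^-}\to\mathbf 1\to0 .$$
Put $X_a(\lambda)=\tau_\lambda j_!i^a$ and $Y_a(\lambda)=\tau_\lambda j_!\pi_{P_a^-}$. Since $j_!v^a=K_{-\alpha_a}[1]$, we obtain exact triangles
$$K_{\lambda-\alpha_a}\to K_\lambda\to X_a(\lambda),\qquad K_{\lambda-\alpha_a}[1]\to Y_a(\lambda)\to K_\lambda . \tag{5.1}$$
By Proposition 4, up to shifts,
$$X_a(\lambda)\cong E_{P_a}(K^{M_a}_\lambda),\qquad Y_a(\lambda)\cong E_{P_a^-}(K^{M_a}_\lambda). \tag{5.2}$$
So (E1) gives
$$j^*X_a(\lambda)=0\ \text{ if }\lambda_a>0,\qquad j^*Y_a(\lambda)=0\ \text{ if }\lambda_a<0. \tag{5.3}$$

**Lemma 7.** *Fix a class $\kappa$ and real numbers $\nu_a$. Let $\Phi$ be an exact functor on the triangulated category generated by the $K_\lambda$ of class $\kappa$. Suppose that $\Phi$ kills $X_a(\lambda)$ when $\lambda_a>\nu_a$ and kills $Y_a(\lambda)$ when $\lambda_a<\nu_a$.*

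*Given $\lambda$, put $y_a=\nu_a-\lambda_a$. Add multiples of the $\alpha_a$ to $\lambda$ to obtain $\lambda'$ such that $y'_a=\nu_a-\lambda'_a$ lies in $[0,1)$ if $y_a\le0$, and in $(0,1]$ if $y_a>0$. Then*
$$\Phi(K_\lambda)\cong\Phi(K_{\lambda'})\Big[\#\{a:y'_a=1\}-\sum_ae(y_a)\Big].$$

*Proof.* If $y_a<0$, the first triangle in (5.1) gives $\Phi(K_\lambda)\cong\Phi(K_{\lambda-\alpha_a})$. If $y_a>1$, the second triangle at $\lambda+\alpha_a$ gives $\Phi(K_\lambda)\cong\Phi(K_{\lambda+\alpha_a})[-2]$. Repeat these moves until $\lambda'$ is reached. When $y_a>0$, the second move is used $\lceil y_a\rceil-1$ times, and $e(y_a)$ equals $2(\lceil y_a\rceil-1)$, plus $1$ if $y'_a=1$. ∎

Note that $y'_a=1$ exactly when $y_a\in\mathbb Z_{>0}$, and $y'_a=0$ exactly when $y_a\in\mathbb Z_{\le0}$. Apply Lemma 7 with $\Phi=j^*$ and $\nu=0$, using (5.3) and Proposition 5. We obtain:

**Theorem 8.** *$j^*K_\lambda\cong v^S[-\sum_ae(-\lambda_a)]$, where $S=\{a:\lambda_a\in\mathbb Z_{<0}\}$.*

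*Proof of Theorem C(3).* Here $H$ is adjoint. Applying $\tau_{-\lambda}$ gives $R\mathrm{Hom}(K_\lambda,K_\eta)=R\mathrm{Hom}_{H(F)}(\mathbf 1,j^*K_{\eta-\lambda})$. By Theorem 8 and (R2), this is one-dimensional. Each $a$ with $\lambda_a>\eta_a$ contributes $e(\lambda_a-\eta_a)+1=2(\lambda_a-\eta_a)$ to its degree. ∎

## 6. Stalks at all points

Now let $H$ be adjoint and fix a class $\kappa$. In this section $\lambda$ and $\eta$ have class $\kappa$.

The $\omega_a$ are coordinates on $\mathfrak a=X_*(T)^\Gamma_{\mathbb R}$. Give $\mathfrak a$ the norm induced by a $W\rtimes\Gamma$-invariant inner product. For $\nu\in\mathfrak a$, split $\Delta=\Delta_+\sqcup\Delta_0\sqcup\Delta_-$ according to the sign of $\langle\alpha,\nu\rangle$ for $\alpha\in a$.

Call $\eta$ *adapted* to $\nu$ if
$$\eta_a=\nu_a\ \ (a\notin\Delta_0),\qquad \nu_a-1\le\eta_a\le\nu_a\ \ (a\in\Delta_0).$$
Call $\nu$ *integral* if an adapted $\eta$ exists.

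Let $\nu$ be integral. Let $P_\nu$ be the parabolic whose roots are those with $\langle\beta,\nu\rangle\ge0$, and let $M_\nu$ be its Levi factor. Let $L\subset M_\nu$ be the standard Levi subgroup with simple roots $\Delta_0$. Let $R\subset P_\nu$ and $R'\subset P_\nu^-$ be the parabolics with Levi factor $L$ that contain $B\cap M_\nu$. Then
$$\theta_R=\sum_{\beta<0,\ \langle\beta,\nu\rangle>0}\beta,\qquad |\theta_{R'}|=|\theta_R|\,\delta_{P_\nu^-},\qquad 2\langle\theta_R,\nu\rangle=\langle2\rho,\nu^+-\nu\rangle,$$
where $\nu^+$ is the dominant conjugate of $\nu$.

All adapted $\eta$ define the same component of $\mathrm{Bun}_L$, and its slope is $\nu$. Its semistable bundle induces the $H$-bundle $b$ of degree $\kappa$ and Harder–Narasimhan slope $\nu^+$. The groups $L\subset R\cap M_\nu\subset M_\nu$ give inner forms $L_b\subset Q\subset H_b$. For a set $S$ of relative simple roots of $L_b$, define
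$$\sigma(\nu,S)=\mathrm{Ind}_{Q(F)}^{H_b(F)}\big(v^S\otimes|\theta_R|\big). \tag{6.1}$$

**Theorem 9.** *Let $b$ have degree $\kappa$ and dominant slope $\nu^+$. Then*
$$i_b^*K_\lambda\cong\bigoplus_\nu\sigma(\nu,S)\Big[-\langle2\rho,\nu^+-\nu\rangle-\sum_ae(y_a)\Big],$$
*where $y_a=\nu_a-\lambda_a$ and $S=\{a\in\Delta_0:y_a\in\mathbb Z_{>0}\}$. The sum is over the $\nu\in W^\Gamma\nu^+$ such that $y_a\in\mathbb Z_{\le0}$ on $\Delta_+$ and $y_a\in\mathbb Z_{>0}$ on $\Delta_-$.*

*Proof.* **Step 1: two families of objects.** Let $\eta$ be adapted to $\nu$, and put $S_\eta=\{a:\eta_a=\nu_a-1\}$. Every $S$ in (6.1) arises in this way. The coordinates of $\eta$ relative to $L$ are the $\eta_a-\nu_a$ with $a\in\Delta_0$. So Proposition 5 gives $K^L_\eta=j_!v^{S_\eta}[-|S_\eta|]$.

Apply Proposition 4 to $j_!\pi_R=E_R(K_0^L)$, and then use (E2) inside $M_\nu$ and (E3). This gives
$$\tau_\eta j_!\pi_R\cong i_{b!}\sigma(\nu,S_\eta)\big[-|S_\eta|-\langle2\rho,\nu^+-\nu\rangle\big]. \tag{6.2}$$
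The same argument with $R'$ and (E4) gives, up to a shift, for $Y\in D_s(H)$,
$$R\mathrm{Hom}(\sigma(\nu,S_\eta),i_b^*Y)\cong R\mathrm{Hom}(\tau_\eta j_!\pi_{R'},Y)=R\mathrm{Hom}(\pi_{R'},j^*\tau_{-\eta}Y). \tag{6.3}$$

**Step 2: induction on the slope.** Let $\nu(\lambda)$ be the unique point of least norm in the box $\{x\in\mathfrak a:\lambda_a\le x_a\le\lambda_a+1\}$. The partial derivative of $|x|^2$ with respect to $x_a$ is a positive multiple of $\langle\alpha,x\rangle$. So a point $\nu$ of the box equals $\nu(\lambda)$ if and only if
$$\nu_a=\lambda_a\ \text{ on }\Delta_+,\qquad \nu_a=\lambda_a+1\ \text{ on }\Delta_- . \tag{6.4}$$

Take $\nu=\nu(\lambda)$ and $\eta=\lambda+\alpha_{\Delta_-}$. Then $\eta$ is adapted to $\nu$. By (R3), the object (6.2) is a finite extension of the objects
$$\tau_\eta j_!v^U=K_{\eta-\alpha_U}[|U|],\qquad U\subset\Delta_+\cup\Delta_-,$$
each occurring once. The term $U=\Delta_-$ is $K_\lambda[|\Delta_-|]$. For every other $U$, the box of $\eta-\alpha_U$ contains $\nu$ but (6.4) fails, so $|\nu(\eta-\alpha_U)|<|\nu|$.

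The numbers $|\nu(\lambda)|$ take finitely many values below any bound. By induction, $K_\lambda$ lies in the triangulated category generated by the objects $i_{b'!}\sigma(\nu',S')$ with $\nu'$ integral and $|\nu'|\le|\nu(\lambda)|$.

**Step 3: splitting the stalk.** Let $\nu=w^{-1}\nu^+$ be integral, and use $w$ to identify $M_\nu$ with $M=M_{\nu^+}$. By (H3), Lemma 2 for $L$, and (2.1), the parameter of every constituent of $\sigma(\nu,S)$ sends $\gamma$ to the $\hat M$-conjugacy class of $w(s)^{\pm1}$ times a central element. The sign and the central element do not depend on $\nu$.

Since $s$ has trivial stabilizer in $W$, these classes are distinct for distinct $\nu$. So there are no nonzero Ext groups between the $\sigma(\nu,S)$ for distinct $\nu$.

By Step 2, on the category generated by the $K_\lambda$, the functor $i_b^*$ therefore splits as a sum $\bigoplus_\nu\Phi_\nu$ of exact functors. The sum is over the integral $\nu\in W^\Gamma\nu^+$, and $\Phi_\nu$ takes values in the category generated by the $\sigma(\nu,S)$. In particular, $\Phi_\nu(Y)=0$ if (6.3) vanishes for every $\eta$ adapted to $\nu$.

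**Step 4: $\Phi_\nu$ satisfies the hypotheses of Lemma 7.** Let $\eta$ be adapted to $\nu$.

If $\lambda_a>\nu_a$, then $\lambda_a-\eta_a>0$. So (6.3) vanishes on $X_a(\lambda)$, by (5.3).

If $\lambda_a<\nu_a$, then $\lambda_a-\eta_a$ is an integer $\le0$. When it is negative, (6.3) vanishes on $Y_a(\lambda)$, again by (5.3).

When it is zero, we have $\eta_a<\nu_a$, so $a\in\Delta_0$. By (5.2), (E2) and Theorem 8, $j^*Y_a(\lambda-\eta)$ is a shift of $\mathrm{Ind}_{P_a^-}(v\otimes\delta_{P_a^-})$, where $v$ is a generalized Steinberg representation of $M_a(F)$. The constituents of $\pi_{R'}$ are $v^U$ with $a\notin U$. So (6.3) vanishes by Frobenius reciprocity and Lemma 1(ii).

**Step 5: conclusion.** By Lemma 7, we may assume that $0\le y_a\le1$ for all $a$. This means that $\nu$ lies in the box of $\lambda$, and the conditions on $\nu$ in the theorem become (6.4).

If (6.4) fails, then $|\nu(\lambda)|<|\nu|$, and $\Phi_\nu(K_\lambda)=0$ by Step 2. If it holds, then $\Phi_\nu$ kills every term of the extension in Step 2 except $K_\lambda[|\Delta_-|]$. So (6.2) gives
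$$\Phi_\nu(K_\lambda)=\sigma(\nu,S)\big[-|S|-|\Delta_-|-\langle2\rho,\nu^+-\nu\rangle\big].$$
Finally, $|S|+|\Delta_-|=\sum_ae(y_a)$. ∎

## 7. Period domains

### Proof of Theorems A and B over $\Lambda$

The flag variety is the Schubert cell of modifications of $\mathcal E_b$ of type $-\mu$, and $\mathcal F^a$ is the locus where the modified bundle is semistable [CFS, §§2–3]. This description is unchanged on passing to $G_{\rm ad}$, and then to $H$ through $\mathrm{Bun}_{G_{\rm ad}}\cong\mathrm{Bun}_H$ [FS, III.4].

Under this identification, $\mathcal E_b$ has slope conjugate to $-\nu_b$. The modified bundles have degree represented by a cocharacter $\xi$ with $\xi_a=-\varepsilon_a$. On that component $j_!\mathbf 1=K_\xi$, by Proposition 5.

Let $V$ be the minuscule representation with weights $-W\mu$. Then $\mathcal S_V=\Lambda[d](d/2)$, where $d=\langle2\rho,\mu\rangle$. Base change and Theorem C(2) give
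$$R\Gamma_c(\mathcal F^a,\Lambda)=i_b^*T_VK_\xi[-d](-d/2)\cong\bigoplus_{\lambda\in W\mu}i_b^*K_{\xi-\lambda}[-\langle2\rho,\mu-\lambda\rangle]. \tag{7.1}$$
By Proposition 3, the eigenvalue of $\gamma$ on the summand indexed by $\lambda$ is $q^{d/2-\langle\rho,\lambda\rangle}=q^{\langle\rho,\mu-\lambda\rangle}$.

Theorem 8 now gives Theorem A. Theorem 9 with $\nu=-u$ gives Theorem B, because $y_a=x_a$ and $\langle2\rho,\nu^+-\nu\rangle=\langle2\rho,\nu_b+u\rangle$. For coefficients in $v^{S_0}$, replace $K_\xi$ by $j_!v^{S_0}=K_{\xi-\alpha_{S_0}}[|S_0|]$. ∎

### Proof of Theorem A over $\mathbb Z/\ell^r$

We work with the action of the adjoint group. Put $M^i_r=H^i_c(\mathcal F^a,\mathbb Z/\ell^r)$. The $v^S(\mathbb F_\ell)$ are absolutely irreducible, so the formula over $\overline{\mathbb F}_\ell$ descends to $M_1^i$.

We have $n(\lambda)\equiv|S(\lambda)|\pmod 2$. Hence every constituent $v^S(\mathbb F_\ell)$ of $M^i_r$ has $|S|\equiv i \pmod 2$, and all Bockstein maps vanish. It follows that $M^i_r/\ell=M^i_1$, and that $M^i_r$ has $r$ times the length of $M_1^i$.

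By (R1), $v^S(\mathbb Z/\ell^r)$ has finite flat dimension over $\mathbb Z/\ell^r$, so it is flat. For $|S|\equiv|U| \pmod 2$, (R2) therefore gives
$$\mathrm{Ext}^1\big(v^S(\mathbb Z/\ell^r),v^U(\mathbb F_\ell)\big)=\mathrm{Ext}^1\big(v^S(\mathbb F_\ell),v^U(\mathbb F_\ell)\big)=0,$$
where the two groups are computed in smooth representations over $\mathbb Z/\ell^r$ and $\mathbb F_\ell$ respectively.

So the surjection $\bigoplus_{n(\lambda)=i}v^{S(\lambda)}(\mathbb Z/\ell^r)\to M_1^i$ lifts to $M_r^i$. The lift is surjective by Nakayama's lemma, and it is bijective by comparing lengths. ∎

### Newton strata

Let $b$ be basic and let $\mathcal F'\subset\mathcal F$ be a Newton stratum. Let $\nu$ be the dominant slope of the modified $H$-bundle on $\mathcal F'$, and define $\Delta_+$ from $\nu$ as in §6. Choose $\eta$ representing the degree of this bundle, with $\nu_a-1<\eta_a\le\nu_a$.

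For $\lambda\in W\mu$ put $x_a=\lambda_a-\eta_a$, and define $S(\lambda)$ and $n(\lambda)$ from these numbers as in Theorem A. Put $Z(\lambda)=\{a\in\Delta_+:x_a=0\}$.

**Theorem 10.** *In the Grothendieck group of finite length representations of $G_b(F)$,*
$$\sum_i[H^i_c(\mathcal F',\Lambda)]\,t^i=\sum_\lambda t^{n(\lambda)}(1+t)^{|\Delta_+\setminus Z(\lambda)|}\sum_{U\subset Z(\lambda)}[v^{S(\lambda)\cup U}],$$
*where $\lambda$ runs over the elements of $W\mu$ with $x_a\ge0$ for all $a\in\Delta_+$.*

*Proof.* By (6.2), the constant sheaf on the corresponding stratum of $\mathrm{Bun}_H$ is $\tau_\eta j_!i^{\Delta_+}$. As in (7.1), $R\Gamma_c(\mathcal F',\Lambda)$ is the sum over $\lambda\in W\mu$ of the complexes $\Psi_\lambda(i^{\Delta_+})$, where
$$\Psi_\lambda=j^*\tau_{\eta-\lambda}j_![-\langle2\rho,\mu-\lambda\rangle].$$

Suppose that $x_a<0$ for some $a\in\Delta_+$. Write $j_!i^{\Delta_+}=E_{P_a}(j_!i^{\Delta_+\setminus a})$. The summand then vanishes by Proposition 4 and (E1).

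Otherwise put $Z=Z(\lambda)$. For $U\subset\Delta_+$, Theorem 8 gives
$$\Psi_\lambda(v^U)=v^{S(\lambda)\cup(U\cap Z)}\big[-n(\lambda)-|U\setminus Z|\big].$$
Filter $i^{\Delta_+}$ by the subrepresentations $\sum_{|U\setminus Z|\le k}i^U$. The functor $\Psi_\lambda$ sends the $k$-th graded piece into degree $n(\lambda)+k$, and the earlier pieces into lower degrees. So all connecting maps vanish, and the formula follows. ∎
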